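# Cantor spectrum for periodic magnetic Schrödinger operators at every irrational flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an electron in the plane, in a constant magnetic field and a smooth periodic potential. For a generic potential we prove that the whole spectrum is a Cantor set, simultaneously for every irrational flux and every nonzero coupling constant. For a generic potential with three-, four- or six-fold rotational symmetry, this Cantor set has Lebesgue measure zero. No tight-binding, semiclassical or strong-field limit is taken, and no arithmetic condition is imposed.

## 1. Introduction

Let $\Gamma\subset\mathbb R^2$ be a lattice with Voronoi cell $\mathcal C$. For a smooth real $\Gamma$-periodic function $V$, consider
$$H=H_{B,V}=(-i\nabla-A)^2+V,\qquad A(x)=\tfrac B2(-x_2,x_1),$$
on $L^2(\mathbb R^2)$. The flux per cell is $\alpha=B|\mathcal C|/2\pi$.

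For rational $\alpha$ the spectrum consists of bands. For irrational $\alpha$ it has been expected since the work of Azbel and Hofstadter to be a *Cantor set*: a closed set with no interior and no isolated points. Freund and Teufel [FT, §1] state the expectation that it is nowhere dense and of measure zero, and note that the known solution applies only to simple tight-binding models. Asymptotic effective Hamiltonians such as theirs do not by themselves decide a question about arbitrarily small gaps.

### Previous results

For the almost Mathieu operator, Cantor spectrum at all irrational fluxes is the Ten Martini theorem of Avila and Jitomirskaya [AJ]. Zero measure at critical coupling is due to Last [La] and Avila–Krikorian [AK]; see [BHJ, BJK] for related models. Ge, Jitomirskaya and You recently proved the Ten Martini theorem for analytic one-frequency Schrödinger operators on $\ell^2(\mathbb Z)$ of Type I [GJY1], and in the supercritical regime [GJY2]; see also [HSY].

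Much less is known for $H_{B,V}$ itself. Helffer and Sjöstrand [HS] obtained Cantor structure for parts of the spectrum. They work with square symmetry, in asymptotic regimes governed by Harper's operator, and with fluxes whose partial quotients are all large. Helffer and Pankrashkin [HP] treated point interactions at special fluxes. For rational flux, Klopp [Kl] proved that the spectrum is generically absolutely continuous. To my knowledge, no potential was known to give Cantor spectrum at all irrational fluxes.

### Results

Let $\Theta$ be a group of rotations about $0$ preserving $\Gamma$. Let $X$ be a separable Fréchet space, continuously embedded in the space of smooth, real, $\Gamma$-periodic, $\Theta$-invariant functions. Assume that $X$ contains the trigonometric polynomials of that space. For example, $X$ may be the whole space, or a separable Banach space of analytic functions.

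Call a subset of $X$ *negligible* if it is both meagre and shy (Haar null) in the sense of [HuSY].

**Theorem A.** *Let $\Theta$ be trivial. For all $V\in X$ outside a negligible set, the spectrum of $H_{B,\lambda V}$ is a Cantor set for every real $\lambda\ne0$ and every $B$ with irrational flux.*

**Theorem B.** *Let $\Theta$ have order $3$, $4$ or $6$. For all $V\in X$ outside a negligible set, the spectrum of $H_{B,\lambda V}$ is a Cantor set of Lebesgue measure zero for every real $\lambda\ne0$ and every $B$ with irrational flux.*

An exceptional set is necessary. Potentials depending on one coordinate give band spectrum, and some of them also give flat bands [D]. The symmetry in Theorem B cannot simply be dropped: Dinaburg, Sinai and Soshnikov [DSS] obtained spectrum of positive measure for anisotropic potentials. The theorems do not decide the question for an individually prescribed $V$.

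### Method

We study the Green functions of $H$ in exponentially weighted spaces. A Fuglede–Kadison determinant shows that they are organised into polygonal chambers of weights (§§2–3). If a conclusion of the theorems fails, these Green functions satisfy a linear identity (§4). Irrationality of the flux makes the identity unstable under nonlocal perturbations (§5). The logarithmic singularity of the Green function, together with $B\neq0$, transfers this instability to perturbations by potentials (§6). The identities therefore have infinite codimension, which lets us treat all $B$ and $\lambda$ at once (§7).

The flux is irrational throughout, except when we discuss continuity in $B$.

## 2. A determinant theorem

Write $x\wedge x'=x_1x_2'-x_2x_1'$. Let $u_\gamma$, $\gamma\in\Gamma$, be the unitaries of the rotation algebra, so that
$$u_\gamma u_\delta=e^{-iB\gamma\wedge\delta/2}u_{\gamma+\delta}.$$
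Consider formal series $a=\sum a_\gamma u_\gamma$ whose coefficients are bounded operators on a separable Hilbert space $\mathfrak h$. Put
$$a^y=\sum e^{y\cdot\gamma}a_\gamma u_\gamma,\qquad \tau(a)=\operatorname{tr}a_0 .$$
We say that $a$ *converges at* $y\in\mathbb R^2$ if $\sum e^{y'\cdot\gamma}\|a_\gamma\|<\infty$ for all $y'$ near $y$.

Given a basis $e_1,e_2$ of $\Gamma$, put $\beta=B\,e_1\wedge e_2=\pm2\pi\alpha$, and use the coordinates $s=y\cdot e_1$, $t=y\cdot e_2$. On $\ell^2(\mathbb Z;\mathfrak h)$, represent $u_{e_1}$ by the shift $S\psi(j)=\psi(j-1)$ and $u_{e_2}$ by multiplication by $e^{i(\theta+j\beta)}$. This turns $a$ into a matrix $a(\theta)$, with
$$a(\theta+\beta)=S^{-1}a(\theta)S,\qquad a^y(\theta)=e^{sj}a(\theta-it)e^{-sj}.$$
The operator $a^y$ is the direct integral of the $a^y(\theta)$ over $\theta\in\mathbb R/2\pi\mathbb Z$. The trace $\tau$ is the mean of the trace of a diagonal entry.

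**Theorem 2.1.** *Suppose that $a-1$ converges in trace norm on a convex open set $\Omega$, and put*
$$R(y)=\tfrac12\tau\log\big((a^y)^*a^y\big).$$
*Either $R\equiv-\infty$, or the following hold.*

1. *$R$ is finite and convex. Locally it is the maximum of finitely many affine functions with gradients in $\Gamma$.*
2. *$a^y$ is invertible if and only if $R$ is differentiable at $y$.*

The function $R$ is a noncommutative Ronkin function (compare [PR]). For cocycles, the corresponding facts are Avila's quantisation of the acceleration [A] and the domination criterion of Avila–Jitomirskaya–Sadel [AJS]. Here no transfer matrix is available, and we give a direct proof.

*Proof.* **Step 1: points of invertibility.** If $a^y$ is invertible, then so is $a^{y'}$ for all complex $y'$ with real part near $y$. By Cauchy's estimates, the inverses are $b^{y'}$ for a single series $b$. Along invertible families we have the standard formula [FK]
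$$dR=\operatorname{Re}\tau(a^{-1}da).\tag{2.1}$$
Thus $R$ is affine near $y$, with gradient $\operatorname{Re}\tau(b\sum\gamma a_\gamma u_\gamma)$.

Let $P_+$ be the projection onto $j\ge0$. The $e_1$-component of this gradient is the mean over $\theta$ of $\operatorname{tr}\big(a^y(\theta)^{-1}[P_+,a^y(\theta)]\big)$. This trace is minus the Fredholm index of the compression of $a^y(\theta)$ to $j\geq0$, an integer independent of $\theta$. Interchanging $e_1$ and $e_2$ shows that the gradient lies in $\Gamma$.

**Step 2: finite determinants.** Translate so that $0\in\Omega$. Let $P$ be the projection onto $|j|\le N$. For small $\sigma$ and small $\operatorname{Im}\theta$, put
$$a_\sigma(\theta)=e^{-\sigma|j|}a(\theta)e^{\sigma|j|},\qquad \ell(\theta,\sigma)=\tfrac12\log\det\big(Pa_\sigma(\theta)^*a_\sigma(\theta)P\big),$$
using the Fredholm determinant on $\operatorname{ran}P$.

The function $\ell$ is plurisubharmonic in any parameters on which $a_\sigma(\theta)$ depends holomorphically. Indeed, for a finite-rank projection it is the logarithm of the norm of a holomorphic exterior product, and the general case follows by approximation. Since $\ell$ does not depend on $\operatorname{Im}\sigma$, it is convex in real $\sigma$. Jensen's inequality gives
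$$\frac1{2\pi}\int_0^{2\pi}\ell(\theta,0)\,d\theta\ \ge\ (2N+1)R(0).\tag{2.2}$$

For $0<\eta<1$ let $f_\eta(x)=\frac12\log\max(x,\eta)$ and $R_\eta(y)=\tau f_\eta((a^y)^*a^y)$. The functions $R_\eta$ are continuous and decrease to $R$ as $\eta\downarrow 0$. With $t=-\operatorname{Im}\theta$, we have uniformly in $\theta$
$$\ell(\theta,\sigma)\le\operatorname{tr}f_\eta(Pa_\sigma^*a_\sigma P)=N\big(R_\eta(\sigma,t)+R_\eta(-\sigma,t)\big)+o(N).\tag{2.3}$$
To see the equality, first replace $f_\eta$ by a polynomial vanishing at $1$. Away from $j=0,\pm N$, the diagonal entries are exponentially close in trace norm to those for $a^{(\mp\sigma,t)}$, and unique ergodicity applies. Then approximate $f_\eta(x)/(x-1)$ uniformly, using $\|P(a_\sigma^*a_\sigma-1)P\|_1=O(N)$.

Apply (2.2) and (2.3) to $a^y$, with $\sigma=0$. They show that $R(y)$ is the limit of the means of $\ell/(2N+1)$. These means are plurisubharmonic in $y$ and depend only on $\operatorname{Re}y$, so they are convex. Hence $R$ is convex, and it is either finite everywhere or identically $-\infty$. Assume it is finite.

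**Step 3: differentiability implies invertibility.** Suppose $R$ is differentiable at $0$ but $a$ is not invertible. Passing to $a^*$, which replaces $R(y)$ by $R(-y)$, we may assume that $a$ is not bounded below.

Let $q$ be a continued-fraction denominator of $\alpha$, let $N=3q$, and put
$$h(\theta,\sigma)=\ell(\theta,\sigma)-6q\big(R(0)-\partial_tR(0)\operatorname{Im}\theta\big).$$
Choose $\delta>0$ small, then $\eta$ small using Dini's theorem, and then $q$ large. Differentiability makes the upper bound (2.3) yield
$$h(\theta,\pm\delta)\le\delta q/100\qquad(|\operatorname{Im}\theta|\le\delta).\tag{2.4}$$

There are a real $\theta_0$ and $\psi\ne0$ with $\|a(\theta_0)\psi\|\le e^{-3\delta q}\|\psi\|$. Summing over $j$ shows that for some $j$,
$$\sum_k\langle k-j\rangle^{-2}\big(\|\psi(k)\|^2+e^{6\delta q}\|(a(\theta_0)\psi)(k)\|^2\big)\le C\|\psi(j)\|^2 .$$
After shifting and normalising, we therefore have
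$$\|\psi(0)\|=1,\qquad\|\psi(k)\|\le C\langle k\rangle,\qquad\|(a(\theta_0)\psi)(k)\|\le Ce^{-3\delta q}\langle k\rangle .$$

For $0\le k<q$ let $\theta_k=\theta_0-k\beta$ and $\phi_k=Pe^{-\delta|j|}S^k\psi$. Then $\|\phi_k\|\ge e^{-\delta q}$ and $\|a_\delta(\theta_k)\phi_k\|\le C_\delta qe^{-3\delta q}$. So on each disc $|\theta-\theta_k|\le e^{-\delta q}$, the operator $Pa_\delta^*a_\delta P$ has an eigenvalue of size $O(e^{-2\delta q})$. This improves the inequality in (2.3), and on these discs
$$h(\theta,\delta)\le\delta q/100-\delta q+O(1).\tag{2.5}$$

Let $p(\theta)=\sum_{k<q}\log|2\sin((\theta-\theta_k)/2)|$. The points $\theta_k$ are equidistributed and $\pi/q$-separated modulo $2\pi$. Hence:

- $p=\delta q/2+o(q)$ on $|\operatorname{Im}\theta|=\delta$;
- $p\ge-\delta q-o(q)$ on the boundaries of the discs;
- $p\le o(q)$ on the real axis.

Apply the maximum principle to $h(\cdot,\delta)-p/2$ on the cylinder $|\operatorname{Im}\theta|\le\delta$ with the discs removed. By (2.4) and (2.5), $h(\theta,\delta)\le-\delta q/5$ for all real $\theta$. Convexity in $\sigma$ and (2.4) then give $\ell(\theta,0)\le6qR(0)-\delta q/20$. For large $q$ this contradicts (2.2).

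Finally, the points of differentiability of a convex function are dense, and its gradients are locally bounded. Steps 1 and 3 now give both assertions. ∎

## 3. Weighted Green functions

The magnetic translations $T_\gamma\psi(x)=e^{iB\gamma\wedge x/2}\psi(x-\gamma)$ commute with $H$. We identify an operator $a$ commuting with them with the series having coefficients
$$a_\gamma=1_{\mathcal C}T_\gamma^*a1_{\mathcal C}\quad\text{on }\mathfrak h=L^2(\mathcal C).$$
This identification respects products and adjoints.

A *test operator* is a finite sum of operators
$$Y=\sum_\gamma T_\gamma|\varphi\rangle\langle\varphi'|T_\gamma^*,\qquad\varphi,\varphi'\in C_c^\infty(\mathbb R^2).\tag{3.1}$$
For this $Y$ we have $\tau(Ya)=\langle\varphi',a\varphi\rangle$.

For $|y|<1$ let
$$H(y)=e^{y\cdot x}He^{-y\cdot x}=(-i\nabla-A+iy)^2+V.$$
Call $(z,y)$ *regular* if $H(y)-z$ is invertible. In that case put
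$$G=G_y(z)=e^{-y\cdot x}(H(y)-z)^{-1}e^{y\cdot x},$$
viewed as a kernel or as a series. It satisfies $G_y(z)^*=G_{-y}(\bar z)$.

We keep $z$ in a bounded set. A bound is called *tame* if it is polynomial in $\nu=1+\|(H(y)-z)^{-1}\|$. The next lemma collects standard estimates.

**Lemma 3.1.**

(a) *$G_y(z)$ is locally constant in $y$. Away from the diagonal its kernel is smooth. There, the kernel and each of its magnetic derivatives are bounded by a tame multiple of $e^{-y\cdot(x-x')-c|x-x'|/\nu}$.*

(b) *Regularity is open in $(z,B,V)$, with the uniform norm on $V$, and $\nu$ is locally bounded. For $\varphi,\varphi'\in C_c^\infty$ and bounded functions $W_i$, the number $\langle\varphi',GW_1G\cdots W_nG\varphi\rangle$ is locally Lipschitz in $(B,V)$, with tame constants.*

(c) *For every $N$, near the diagonal,*
$$G(x,x')=-\tfrac1{2\pi}e^{iBx'\wedge x/2}\,U^{(N)}(z;x,x')\log|x-x'|+\text{a tamely bounded }C^N\text{ function}.$$
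*Here $U^{(N)}$ is a sufficiently long truncation of*
$$U=\sum_{j,l\ge0}\frac{z^j\,h_l(x,x')}{j!\,(j+l)!}\Big(-\frac{|x-x'|^2}4\Big)^{j+l}.\tag{3.2}$$
*The $h_l$ are smooth and $\Theta$-invariant, $h_l(x',x)=\overline{h_l(x,x')}$, $h_0=1$, and $h_1$ is real.*

*Proof.* (a) This is the Combes–Thomas argument: the resolvent is holomorphic in $y$ in a ball of radius $c/\nu$. Interior elliptic estimates give the pointwise bounds.

(b) Take a quadratic partition of unity at a large scale $\rho$. On each piece, a gauge transformation makes the vector potentials for $B$ and $B'$ differ by $O(\rho|B-B'|)$. The commutators with the partition are $O(1/\rho)$ in the magnetic $H^1$ norm. So the lower bounds for $H(y)-z$ and its adjoint persist for $B'$ near $B$.

The Lipschitz bound follows from the resolvent identity. The coefficients of $H_{B'}-H_B$ are $O(|B-B'|\langle x\rangle^2)$. They act on vectors which, after multiplication by $e^{y\cdot x}$, decay exponentially at rate $c/\nu$.

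(c) Let $z_0$ be very negative, $r=(H-z_0)^{-1}$ and $\zeta=z-z_0$. Then
$$G=\sum_{n<2M}\zeta^nr^{n+1}+\zeta^{2M}r^MGr^M .$$
For large $M$ the last term has a tamely bounded $C^N$ kernel. In $r^{n+1}=\frac1{n!}\int_0^\infty t^ne^{tz_0}e^{-tH}dt$, insert the heat kernel expansion [BGV, Ch. 2]
$$e^{-tH}(x,x')\sim(4\pi t)^{-1}e^{iBx'\wedge x/2}e^{-|x-x'|^2/4t}\sum_l t^lh_l(x,x').$$
This gives (3.2). The first transport equation gives $h_1=-\int_0^1V(x'+s(x-x'))\,ds-B^2|x-x'|^2/12$. ∎

### Chambers

With $r$ and $\zeta$ as above, put $a(z)=1-\zeta^2r^2$. The coefficients of $r$ are Hilbert–Schmidt, and they decay at an exponential rate which is large when $z_0$ is very negative. So Theorem 2.1 applies on $|y|<1$ and defines $R(z,y)$.

The operator $a(z)^y$ is similar to $1-\zeta^2(H(y)-z_0)^{-2}$. It is therefore invertible exactly when $(z,y)$ is regular, and its inverse is the series
$$1+\tfrac\zeta2\big(G_y(z)-G_0(2z_0-z)\big).\tag{3.3}$$

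Call $\nabla_yR(z,y)\in\Gamma$ the *slope* of a regular pair. The slope is locally constant in $(z,y)$. For fixed $z$, the regular $y$ with a given slope form a convex open set, which we call a *chamber*. The function $G_y(z)$ is constant on each chamber. Conversely, $G_y(z)$ determines the slope, by (2.1) and (3.3). Thus **two regular weights give the same Green function if and only if they lie in the same chamber.**

For nonreal $z$, the pair $(z,0)$ has slope $0$, by deformation to $a(z_0)=1$. For real $E$, the function $R(E,\cdot)$ is even and $\Theta$-invariant. If $d\mathcal N$ is the density of states measure, then
$$R(z,0)=\int\log\Big|1-\frac{\zeta^2}{(E'-z_0)^2}\Big|\,d\mathcal N(E').\tag{3.4}$$
In particular $R(z,0)$ is subharmonic, and it is finite at almost every real energy.

## 4. Failure of the theorems forces an identity

Below, $\mathbb D$ is a closed disc and $I$ is an open interval. The discs, intervals and weights have rational data, so there are only countably many choices.

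**Type I.** The disc $\mathbb D$ is centred on $\mathbb R$ and contains $I$. The pairs $(z,\pm y)$ are regular for $z\in\mathbb D$, and $G_0(z)\ne G_{\pm y}(z)$ for $z\in\mathbb D\setminus\mathbb R$. As distributions on $I$,
$$G_0(E+i0)+G_0(E-i0)=G_y(E)+G_{-y}(E).$$

**Type II.** The pairs $(z,y_j)$, $j=1,\dots,4$, are regular for $z\in\mathbb D$, and on $\mathbb D$
$$G_{y_1}+G_{y_4}=G_{y_2}+G_{y_3},\qquad G_{y_1}\not\equiv G_{y_2},\qquad G_{y_1}\not\equiv G_{y_3}.$$
Moreover, some $\xi\in\mathbb R^2$ satisfies
$$y_j\cdot(\xi-g\xi)<0\quad\text{for all }j\text{ and all }g\in\Theta\setminus\{1\}.\tag{4.1}$$

**Type III.** The disc $\mathbb D$ is centred at $0$, and $\operatorname{spec}H\cap\mathbb D=\{0\}$.

If $E$ is an isolated point of the spectrum, then $H-E$ satisfies a condition of Type III. The other two types arise as follows.

**Proposition 4.1.**

(i) *If $\operatorname{spec}H$ contains an interval, an identity of Type I holds.*

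(ii) *If $|\Theta|\ge3$ and $\operatorname{spec}H$ has positive measure, an identity of Type II holds.*

### 4.1. A Kotani lemma

Let $\mathbb D$ be centred on $\mathbb R$, and let $(z,y)$ be regular with slope $v$ for $z\in\mathbb D$. By convexity,
$$u(z)=R(z,0)-R(z,y)+v\cdot y\ \ge0 .$$
By (2.1), $R(z,y)$ is harmonic in $z$.

The next lemma is a version of Kotani's reflectionless identity [Ko]. The use of such an identity to exclude intervals goes back to [AJ].

**Lemma 4.2.** *For almost every real $E$ with $u(E)=0$,*
$$G_0(E+i\eta)+G_0(E-i\eta)\longrightarrow G_y(E)+G_{-y}(E)\qquad(\eta\downarrow0)$$
*against test operators. If $u$ vanishes on an open interval, the convergence is locally uniform there.*

*Proof.* The function $u$ is nonnegative and upper semicontinuous, so it is continuous at its zeros. By (3.4) and Fatou's theorem, $\partial_\eta u(E+i\eta)$ has a finite limit for almost every $E$. If also $u(E)=0$, then $u(E+i\eta)/\eta$ has the same limit. On an interval of zeros, both limits are locally uniform by Schwarz reflection.

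Let $Y$ be a self-adjoint test operator with $\|Y\|\le1$. For small complex $w$, define $u(z,w)$ by replacing $H$ with $H+wY$. Theorem 2.1 still gives $u(z,w)\ge0$. The function is pluriharmonic where $\operatorname{Im}z>|\operatorname{Im}w|$, because $H+wY-z$ is invertible there. By (2.1),
$$\partial_{\operatorname{Re}w}R(z,y)\big|_{w=0}=\operatorname{Re}\tau\big(Y[G_y(z)+G_0(2z_0-z)-2r]\big).$$
Hence $\partial_{\operatorname{Re}w}u(z,0)=\operatorname{Re}\tau\big(Y[G_0(z)-G_y(z)]\big)$.

A nonnegative pluriharmonic function on the unit bidisc satisfies $|\nabla_1u|+|\nabla_2u|\le2u$ at the origin. This is Harnack's inequality on the discs $\zeta\mapsto(e^{i\phi_1}\zeta,e^{i\phi_2}\zeta)$.

Let $z+w$ and $z-w$ range over a fixed small disc in the upper half-plane tangent to $\mathbb R$ at $E$. After a Möbius transformation, the inequality gives at $(E+i\eta,0)$
$$\big((\partial_\eta u)^2+(\partial_{\operatorname{Re}w}u)^2\big)^{1/2}\le|\partial_zu+\partial_wu|+|\partial_zu-\partial_wu|\le(1+O(\eta))\,\frac u\eta .$$
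So $\partial_{\operatorname{Re}w}u\to0$, which is the assertion. ∎

### 4.2. Proof of Proposition 4.1(i)

Suppose $R(E,0)$ is finite. Choose a rational $y$ in a chamber at energy $E$ whose closure contains $0$. Then $u(E)=0$, for a suitable disc $\mathbb D$ around $E$. In particular $R(\cdot,0)$ is finite near $E$ and continuous at $E$.

Hence a subinterval of the spectrum is covered by countably many closed sets of the form $\{u=0\}$. By Baire's theorem, one of them contains an interval $I\subset\operatorname{spec}H$. Lemma 4.2 gives the required identity on $I$.

The slope $v$ at $y$ is not $0$. Otherwise, for $E\in I$, the even convex function $R(E,\cdot)$ would be minimal near both $y$ and $-y$. It would then be constant near $0$, and Theorem 2.1 would give $E\notin\operatorname{spec}H$. Since nonreal $(z,0)$ has slope $0$, we conclude that $G_0(z)\ne G_{\pm y}(z)$. ∎

### 4.3. Proof of Proposition 4.1(ii)

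**Step 1: the jumps at the origin.** For almost every $E\in\operatorname{spec}H$, Theorem 2.1 gives
$$R(E,y)=R(E,0)+\max_{v\in\Delta}v\cdot y\quad\text{for small }y,\tag{4.2}$$
where $\Delta$ is the convex hull of at least two lattice points. The set $\Delta$ is invariant under $-1$ and $\Theta$, so it is a two-dimensional polygon.

Let $d_1,\dots,d_k$, $k\geq2$, be primitive lattice vectors in the directions of its edges. The lines $d_i^\perp$ cut the plane into open sectors $\Xi_v$, one for each vertex $v$. Choose a small rational $y_v\in\Xi_v$, and a disc $\mathbb D$ around $E$ on which all $(z,y_v)$ are regular. Write $G_v=G_{y_v}$.

By countability, the same data serve for a set of $E$ of positive measure. On this set, Lemma 4.2 shows that $G_v+G_{-v}$ is almost everywhere independent of $v$. By analyticity, this holds throughout $\mathbb D$.

Suppose $\Xi_v$ and $\Xi_{v'}$ are adjacent along $d_i^\perp$, with $y_v\cdot d_i>0$. Then
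$$D_i:=G_v-G_{v'}=G_{-v'}-G_{-v}\ne0.\tag{4.3}$$
Thus the jump is the same across both halves of the line. The series $aG_y=(H+z-2z_0)r^2$ does not depend on $y$, so $aD_i=0$.

The identity (4.3) need not satisfy (4.1). To move it away from the origin, we fix one of these energies $E$ and pass to nearby nonreal $z$.

**Step 2: a finite-dimensional cocycle.** Finite-dimensional centres of long-range operators play a similar role in [GJY2, LWYZ].

Fix $i$, write $D=D_i$, and choose a basis with $e_1=d_i$. Write $\gamma=me_1+ne_2$. Choose $s_0,t_0>0$ so that the points $(\pm s,\pm t_0)$, $0<s\le s_0$, lie in the four sectors occurring in (4.3), within the region where (4.2) holds.

Let $\varepsilon>0$ be small, and let $z$ be close enough to $E$, depending on $\varepsilon$. The four weights $(\pm\varepsilon,\pm t_0)$ remain regular with unchanged slopes. So (4.3) gives
$$\|D_\gamma\|\le Ce^{\varepsilon|m|-t_0|n|}.$$
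For $|\operatorname{Im}\theta|<t_0$, let $\mathcal V(\theta)$ be the span of the columns of $D(\theta)$, in the space with norm $\|e^{-2\varepsilon|j|}\psi\|$. Its elements solve $a(\theta)\psi=0$.

At $(z,\theta)=(E,-it_0)$, the operator $e^{-s_0|j|}a(\theta)e^{s_0|j|}$ is Fredholm. Indeed, up to a compact operator it is the direct sum of half-line compressions of the invertible operators $a^{(\pm s_0,t_0)}(0)$. So $\dim\mathcal V(\theta)\le\varrho_0$ on an open set of $\theta$, with $\varrho_0$ independent of $\varepsilon$ and $z$. By analyticity this bound holds for all $\theta$.

We have $\mathcal V(\theta+\beta)=S^{-1}\mathcal V(\theta)$. The set where the dimension drops is discrete in the cylinder and invariant under an irrational rotation, so it is empty. Thus $\mathcal V$ is a holomorphic vector bundle of some rank $\varrho\le\varrho_0$. Holomorphic bundles on open Riemann surfaces are trivial [Fo, §30]. Choose a holomorphic frame $\Psi(\theta)$, and define $M(\theta)\in GL_\varrho(\mathbb C)$ by
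$$S^{-1}\Psi(\theta)=\Psi(\theta+\beta)M(\theta).$$
The iterates $M_j$ of this cocycle satisfy, locally uniformly in $\operatorname{Im}\theta$,
$$\|M_j(\theta)\|\le Ce^{2\varepsilon|j|},\qquad\|(\Psi(\theta)c)(j)\|\le C|M_j(\theta)c|.\tag{4.4}$$

**Step 3: splitting the jumps.** Apply Theorem 2.1 on $\mathbb R\times(-t_0,t_0)$ to the series $\hat a$ defined by
$$(\hat a(\theta)c)(j)=c(j)-M(\theta+(j-1)\beta)\,c(j-1).$$
By (4.4) and Neumann series, $\hat a^{(s,t)}$ is invertible for $|s|>2\varepsilon$. Its function $\hat R$ vanishes for $s<-2\varepsilon$ and has $s$-derivative $\varrho$ for $s>2\varepsilon$. Convexity gives $0\le\hat R\le5\varrho_0\varepsilon$ for $s\le3\varepsilon$.

Consequently, for $s<3\varepsilon$ and $|t|<t_0/2$,
$$|\partial_t\hat R|\le10\varrho_0\varepsilon/t_0<1.$$
This derivative is an integer, so it vanishes. Hence there is a finite set $\Sigma_i\subset[-2\varepsilon,2\varepsilon]$ such that, for $s\notin\Sigma_i$, one inverse series $\hat b$ of $\hat a$ converges on all of $\{s\}\times(-t_0/2,t_0/2)$. This series is locally constant in $s$.

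Put $\Pi(\theta)=\hat b(\theta)_{00}$. The equation $\hat a\hat b=1$ gives
$$\hat b_{j0}=M_j\Pi\quad(j\ge0),\qquad \hat b_{j0}=M_j(\Pi-1)\quad(j<0).$$
Write the zeroth column of $D(\theta)$ as $\Psi(\theta)\Phi(\theta)$. Define series $D_i^+(s)$ and $D_i^-(s)$ by the zeroth columns $\Psi\Pi\Phi$ and $\Psi(1-\Pi)\Phi$. Then
$$D_i=D_i^++D_i^-,\qquad aD_i^\pm=0 .$$
By (4.4) and Cauchy's estimates, with $\kappa=t_0/3$,
$$\begin{aligned}\|(D_i^\pm)_\gamma\|&\le Ce^{2\varepsilon|m|-\kappa|n|}&&\text{for all }m,\\ e^{sm}\|(D_i^\pm)_\gamma\|&\le Ce^{-c|m|-\kappa|n|}&&\text{for }\pm m\ge0.\end{aligned}\tag{4.5}$$
Here $C$ and $c>0$ may depend on $s,z,\varepsilon$, but $\kappa$ does not. The Neumann series also show that $D_i^+=D_i$ for $s<-2\varepsilon$ and $D_i^+=0$ for $s>2\varepsilon$.

**Step 4: all Green functions near the origin.** We claim that there is $\rho>0$, independent of $\varepsilon$, such that
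$$G_y=G_v-\sum_{i:\,y_v\cdot d_i>0}D_i^+(y\cdot d_i)+\sum_{i:\,y_v\cdot d_i<0}D_i^-(y\cdot d_i)\tag{4.6}$$
whenever $y$ is regular, $|y|<\rho$, and $y\cdot d_i\notin\Sigma_i$ for all $i$.

By (4.3), the right side does not depend on $v$. To estimate its coefficient at $\gamma$, choose $v$ with $\gamma\in\overline{\Xi_v}$.

The series $G_v$ converges at a fixed point on the bisector of $\Xi_v$. So its coefficients decay on $\overline{\Xi_v}$ at an exponential rate independent of $\varepsilon$. For a term $D_i^\pm$ that occurs, we have $\pm\gamma\cdot d_i\ge0$. Hence either $\pm m\ge0$, or $|m|\le C_0|n|$ with $C_0$ depending only on the basis. In both cases (4.5) gives exponential decay after multiplication by $e^{y\cdot\gamma}$, provided $\rho$ and $\varepsilon$ are small.

Thus the right side of (4.6) converges at $y$. Multiplying either side by $a$ gives the same series. Since $a^y$ is invertible, (4.6) follows.

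**Step 5: a crossing away from the origin.** Since $D_i\ne0$, the function $D_i^+$ has a nonzero jump at some $s_i\in\Sigma_i$. The lines $\mathcal L_i=\{y\cdot d_i=s_i\}$, $i=1,2$, meet at a point $y_*=O(\varepsilon)$.

By (4.6), $G_y$ jumps across both lines, so they contain no regular points near $y_*$. If $z$ is nonreal, then $(z,0)$ is regular, and therefore $y_*\neq0$.

Choose two points of $\mathcal L_1$ very close to $y_*$, on opposite sides of it. Take rational regular weights $y_1,y_2$ close to the first point, on the two sides of $\mathcal L_1$. Take $y_3,y_4$ correspondingly close to the second point. Then (4.6) gives
$$G_{y_1}-G_{y_2}=G_{y_3}-G_{y_4}\ne0.$$
The segment $[y_1,y_3]$ meets $\mathcal L_2$. Since chambers are convex, $G_{y_1}\ne G_{y_3}$. Condition (4.1) holds with $\xi=-y_*$, because $y_*\cdot gy_*<|y_*|^2$ for $g\neq1$.

This construction works for every nonreal $z$ near $E$. So one choice of the $y_j$, and of a rational disc on which they are regular, serves for uncountably many $z$ in the interior of that disc. By analyticity the identity holds on the whole disc. ∎

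## 5. Instability under nonlocal perturbations

Fix $(B,V)$ satisfying a condition of Type I, II or III. In Type I, assume that $\Theta$ is trivial. For an expression $F=F(z,G)$, holomorphic in $z$ and tamely bounded, define
$$\Lambda_\chi[F]=\begin{cases}\displaystyle\int_I\chi\,\big\{F(G_0(E+i0))+F(G_0(E-i0))-F(G_y)-F(G_{-y})\big\}\,dE&\text{(I)},\\[2mm]\displaystyle\int_I\chi\,\big\{F(G_{y_1})+F(G_{y_4})-F(G_{y_2})-F(G_{y_3})\big\}\,dz&\text{(II)},\\[2mm]\displaystyle\frac1{2\pi i}\oint_{\partial\mathbb D}\chi(z)\,z\,F(G_0)\,dz&\text{(III)}.\end{cases}$$
In Type II, $I$ is the horizontal diameter of $\mathbb D$. We take $\chi\in C_c^\infty(I)$ in Types I and II, and $\chi\in\mathbb C[z]$ in Type III. In every case
$$\Lambda_\chi[G]=0,\qquad\Lambda_\chi[zF]=\Lambda_{z\chi}[F].\tag{5.1}$$

In Type I, take an almost analytic extension of $\chi$. Stokes' theorem rewrites the boundary values as integrals over nonreal $z$, against a compactly supported density that is $O(|\operatorname{Im}z|^\infty)$. Thus $\Lambda_\chi$ is always integration against a measure for which tame quantities are integrable, uniformly near $(B,V)$. This justifies interchanging $\Lambda_\chi$ with the sums and derivatives below.

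Let $\mathcal T$ be the algebraic tensor product spanned by the elements $\omega=\chi\otimes\varphi\otimes\overline{\varphi'}$. It is a $\mathbb C[z]$-module through its first factor. With $Y$ as in (3.1), define
$$K_\omega=\sum_{g\in\Theta}g\,\Lambda_\chi[GYG]\,g^{-1},$$
and extend linearly. Here rotations act on functions in the usual way, and they commute with $H$. The kernel $K_\omega$ is smooth, and (5.1) gives
$$HK_\omega=K_\omega H=K_{z\omega}.\tag{5.2}$$

**Proposition 5.1.** *The space $\{K_\omega:\omega\in\mathcal T\}$ is infinite-dimensional.*

*Proof.* Let $Z=|\varphi\rangle\langle\varphi'|$, with $\varphi,\varphi'$ smooth and supported in the interior of $\mathcal C$. Then $Y=Zu_\gamma$ is a test operator, and
$$(GYG)_{\gamma+\delta}=e^{-iB\gamma\wedge\delta/2}\sum_\mu e^{-iB\mu\wedge\gamma}\,e^{-iB\mu\wedge\delta/2}\,G_\mu ZG_{\delta-\mu}.\tag{5.3}$$
In this formula the subscripts denote coefficients of series, and the sum converges absolutely.

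Because the flux is irrational, the characters $\mu\mapsto e^{-iB\mu\wedge\gamma}$, $\gamma\in\Gamma$, are dense in the dual torus of $\Gamma$. Moreover, each nonempty open subset of that torus is visited by a relatively dense set of $\gamma$.

*Types I and II.* Suppose the space is finite-dimensional. By (5.2), some nonzero polynomial $p$ satisfies $K_{p\omega}=0$ for all $\omega$. Shrink $I$ to avoid the zeros of $p$. Then all $K_\omega$ vanish.

Fix $\delta$ and consider the coefficient of $K_\omega$ at $\gamma+\delta$. In Type II, a term with $g\ne1$ is bounded by $C\max_je^{y_j\cdot(\gamma-g^{-1}\gamma)}$. By (4.1), it tends to zero as $\gamma\to\infty$ within a bounded distance of the ray $\mathbb R_+\xi$. In Type I there are no such terms.

It follows that the absolutely convergent Fourier series obtained by applying $\Lambda_\chi$ to the sum in (5.3) vanishes on the whole dual torus. Hence
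$$\Lambda_\chi[G_\mu ZG_{\mu'}]=0\quad\text{for all }\mu,\mu',Z,\chi.$$
So every finite linear combination $l(G)$ of matrix elements $\langle\varphi',G_\mu\varphi\rangle$ satisfies $\Lambda_\chi[l]=\Lambda_\chi[l^2]=0$. This says that on $I$
$$l_1+l_4=l_2+l_3,\qquad l_1^2+l_4^2=l_2^2+l_3^2.$$
In Type II, $l_j=l(G_{y_j})$. In Type I, $l_2,l_3$ are $l(G_{\pm y})$, and $l_1,l_4$ are $l(G_0)$ on the upper and lower half-discs. The first equation shows that $l_1$ and $l_4$ continue holomorphically across $I$, so both equations hold pointwise.

The two equations give $(l_1-l_2)(l_1-l_3)=0$. By the definitions of Types I and II, we can choose $l$ so that neither holomorphic factor vanishes identically. This is a contradiction.

*Type III.* Here $\Lambda_1[GYG]=P_0YP_0$, where $P_0$ is the spectral projection at $0$. Its coefficients decay exponentially. Choose $Z$ and $\delta$ with $(P_0ZP_0)_\delta\ne0$. Let $\gamma\to\infty$ along a sequence whose characters tend to $1$.

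Every fixed coefficient of the corresponding $K_\omega$ tends to zero. By (5.3), the norm of the coefficient at $\gamma+\delta$ tends to $\|(P_0ZP_0)_\delta\|$; the terms with $g\ne1$ contribute $o(1)$, since $|\gamma-g\gamma|\to\infty$. In a finite-dimensional space of bounded sequences, coefficientwise convergence implies uniform convergence. So the space is infinite-dimensional. ∎

## 6. Instability under perturbations of the potential

Define, linearly in $\omega$,
$$f_\omega(B,V)=\Lambda_\chi\big[\langle\varphi',G\varphi\rangle\big].$$
These functions are defined near the given $(B,V)$, and they vanish wherever the chosen condition holds. By Lemma 3.1(b), they are smooth in $V$, and all their $V$-derivatives are locally Lipschitz in $(B,V)$. We write $d$ for differentiation in $\Theta$-invariant directions $W$.

**Proposition 6.1.** *At the given point, at least one of the following holds.*

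1. *The differentials $df_\omega$ span an infinite-dimensional space.*
2. *For some $\omega$, $df_\omega=0$ and $d^2f_\omega$ has infinite rank.*

The proof recovers $K_\omega$ from the logarithmic singularity of the kernel of $d^2f_\omega$. We first prove the algebraic statement that makes this possible.

### 6.1. A formal lemma

Fix $x_0\in\mathbb R^2$, and work with formal power series in $x\in\mathbb R^2$. In the symmetric gauge centred at $x_0$, the operator $H$ and its complex conjugate are
$$\mathsf h=-\Delta-BL+w,\qquad\mathsf h'=-\Delta+BL+w,$$
where $L=-i(x_1\partial_2-x_2\partial_1)$ and $w=B^2|x|^2/4+V(x_0+x)$.

Let $U,U'\in\mathbb C[z][[x]]$ be the Taylor series of (3.2) at $(x_0+x,x_0)$ and at $(x_0,x_0+x)$, respectively. Give the monomial $z^jx_1^{a}x_2^{b}$ the *weight* $2j-a-b$. By Lemma 3.1(c):

- $U$ has weight at most $0$, and its part of weight $0$ is the Bessel function $J=J_0(\sqrt z\,|x|)$;
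- $U'/U-1$ has weight at most $-4$.

**Lemma 6.2.** *Let $B\ne0$, and let $\mathfrak M$ be a $\mathbb C[z]$-module. Suppose $k,k'\in\mathfrak M[[x]]$ satisfy*
$$(\mathsf h-z)k=0,\qquad(\mathsf h'-z)k'=0,\qquad k(0)=k'(0).$$
*Put $Q=U'k+Uk'$.*

(a) *The coefficients of $k$ lie in the submodule generated by the coefficients of $Q$.*

(b) *If the coefficients of $Q$ span a finite-dimensional space over $\mathbb C$, they are torsion elements.*

*Proof.* Let $\rho=U'/U$. Applying $\mathsf h'-z$ to $Q/U=\rho k+k'$ gives
$$2BLk=(\mathsf h'-z)(Q/U)-\mathcal Pk,\qquad\mathcal P=2B(\rho-1)L+[\mathsf h',\rho].\tag{6.1}$$
We also have
$$\Delta k=(-BL+w-z)k.\tag{6.2}$$
The operator $\mathcal P$ raises the degree in $x$ by at least $2$ and lowers the weight by at least $2$.

Let $k_n$ be the part of $k$ of degree $n$ in $x$. Equations (6.1) and (6.2) express $Lk_n$ and $\Delta k_n$ through $Q$ and $k_0,\dots,k_{n-2}$. A rotation-invariant harmonic polynomial is constant. So for $n\ge1$, the map $k_n\mapsto(Lk_n,\Delta k_n)$ has a $\mathbb C$-linear left inverse. Since $k_0=Q(0)/2$, induction proves (a).

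For (b), suppose some coefficient of $Q$ is not torsion. Then some $\mathbb C[z]$-linear map $\mathfrak M\to\mathbb C(z)$ does not annihilate it. Apply this map and clear denominators. We may then assume that $0\ne Q\in\mathbb C[z][[x]]$ has bounded degree in $z$. Its part $Q_*$ of highest weight, say $d$, is a nonzero polynomial in $(z,x)$.

The induction used for (a) shows that $k\in\mathbb C[z][[x]]$ has weight at most $d+2$. Let $k_*$ be its part of weight $d+2$. The highest-weight parts of (6.1) and (6.2) read
$$2BLk_*=-(\Delta+z)(Q_*/J),\qquad(\Delta+z)k_*=0 .$$
Hence $(\Delta+z)^2(Q_*/J)=0$.

Set $z=1$; the polynomial $Q_*$ remains nonzero, because it is homogeneous for the weight. The entire function $J^5(\Delta+1)^2(Q_*/J)$ vanishes identically. On $\{J=0\}$ it equals $24\,Q_*|\nabla J|^4$. Since $J_0$ has infinitely many simple positive zeros, $Q_*$ vanishes on infinitely many concentric circles. So $Q_*=0$, a contradiction. ∎

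### 6.2. Proof of Proposition 6.1

For $\omega=\chi\otimes\varphi\otimes\overline{\varphi'}$, the resolvent expansion gives
$$d^2f_\omega(W_1,W_2)=\int_{\mathcal C}\!\int_{\mathbb R^2}\Lambda_\chi\big[G(x,x')\,(GYG)(x',x)+G(x',x)\,(GYG)(x,x')\big]\,W_1(x)W_2(x')\,dx'\,dx .$$
In each product, the magnetic phases and the weights $e^{\pm y\cdot(x-x')}$ cancel. By Lemma 3.1, periodisation in $x'$ gives a kernel on the torus $\mathbb R^2/\Gamma$. It is smooth off the diagonal. Near the diagonal it is, for every $N$, a smooth function times $\log|x-x'|$ plus a $C^N$ function. The Hessian on invariant functions is represented by the average of this kernel over $\Theta\times\Theta$.

Let $x_0$ have trivial stabiliser in $\Theta$, as a point of the torus. Let $k(\omega)$ and $k'(\omega)$ be the Taylor series of $e^{-iBx'\wedge x/2}K_\omega(x,x')$ at $(x_0,x_0)$, in the first and second variable respectively, with the other variable held at $x_0$. Regard $k$ and $k'$ as series with coefficients in the algebraic dual $\mathfrak M=\mathcal T^*$. By (5.2), they satisfy the hypotheses of Lemma 6.2.

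Near $(x_0,x_0)$, only the pairs $(g,g)\in\Theta\times\Theta$ contribute a singularity to the averaged kernel. So at $x'=x_0$, the Taylor series of its logarithmic coefficient is a nonzero constant times $Q(\omega)$, where $Q=U'k+Uk'$.

Suppose $d^2f_\omega$ has finite rank. The corresponding symmetric operator maps $C^\infty$ to $C^\infty$, so its kernel is a finite sum of products of smooth functions. A nonzero homogeneous polynomial of degree $n$ times $\log|x|$ is not $C^n$. Therefore $Q(\omega)=0$ for every $x_0$ as above.

Now suppose that both alternatives of the proposition fail. Then $\mathcal T_0=\{\omega:df_\omega=0\}$ has finite codimension, and $Q$ vanishes on $\mathcal T_0$. Thus all coefficients of $Q$, for all these $x_0$, lie in one finite-dimensional subspace of $\mathfrak M$.

By Lemma 6.2(b), these coefficients are torsion, so they generate a finite-dimensional submodule $\mathfrak M_0$. By Lemma 6.2(a), all coefficients of $k$ lie in $\mathfrak M_0$. Let $\mathcal T_1\subset\mathcal T$ be the annihilator of $\mathfrak M_0$. It is a submodule of finite codimension. For $\omega\in\mathcal T_1$ and every $n\geq 0$, the function $K_{z^n\omega}(\cdot,x_0)$ vanishes to infinite order at $x_0$.

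For such $\omega$, define $F(x,t)$ by inserting the entire function $\cosh(t\sqrt z)$ under $\Lambda$ in the definition of $K_\omega(x,x_0)$:
$$F(x,t)=\sum_{n\ge0}\frac{t^{2n}}{(2n)!}K_{z^n\omega}(x,x_0).$$
This function is smooth on $\mathbb R^3$. It solves the elliptic equation $(H-\partial_t^2)F=0$ and vanishes to infinite order at $(x_0,0)$. By strong unique continuation [Ar], $F\equiv0$.

The admissible points $x_0$ are dense, so $K_\omega=0$ for all $\omega\in\mathcal T_1$. Since $\mathcal T_1$ has finite codimension, this contradicts Proposition 5.1. ∎

## 7. Proof of Theorems A and B

Let $p=(B,\lambda,E)\in\mathbb R^3$. For each choice of type and rational data, let $\mathcal Z\subset\mathbb R^3\times X$ be the set of $(p,V)$ such that:

- the flux is irrational and $\lambda\ne0$;
- $H_{B,\lambda V-E}$ satisfies the chosen condition.

Use Types I and III for Theorem A, and Types II and III for Theorem B. By §4, every $V$ for which the conclusion fails lies in the projection to $X$ of one of these countably many sets. It suffices to show that each projection is negligible.

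Regard the $f_\omega$ as functions of $(p,V)$. Proposition 6.1 holds for directions in $X$, because $\lambda\ne0$ and invariant trigonometric polynomials are uniformly dense among invariant functions. For $r\in\{0,1,\dots,\infty\}$, let $\mathcal Z_r\subset\mathcal Z$ be the set where the $df_\omega$ span a space of dimension $r$.

**Claim.** *Near each point of $\mathcal Z_r$ there is a map $\mathbf g(p,V)\in\mathbb R^4$ that vanishes on $\mathcal Z_r$ and has surjective $V$-differential at that point. It is Lipschitz in $(p,V)$, and its $V$-differential is continuous.*

If $r=\infty$, choose four suitable real or imaginary parts of the $f_\omega$.

If $r<\infty$, choose $\omega_1,\dots,\omega_r$ and $W_1,\dots,W_r\in X$ with
$$c_0=\det\big(df_{\omega_i}(W_j)\big)_{1\le i,j\le r}\ne0$$
at the point. Take $\omega_0$ from the second alternative of Proposition 6.1. For $W_0\in X$, the function
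$$g_{W_0}=\det\big(df_{\omega_i}(W_j)\big)_{0\le i,j\le r}$$
vanishes on $\mathcal Z_r$. At the given point its zeroth row is zero. Hence, at that point,
$$dg_{W_0}\equiv c_0\,d^2f_{\omega_0}(W_0,\cdot)\quad\text{modulo the span of the }d^2f_{\omega_0}(W_j,\cdot),\ 1\le j\le r.$$
As $W_0$ varies, these differentials span an infinite-dimensional space. Four suitable real or imaginary parts prove the claim.

Choose a four-dimensional subspace $X_0\subset X$ on which $d\mathbf g$ is invertible. Take a small compact neighbourhood of $p$ and a small closed convex neighbourhood of $V$. Within them,
$$\mathbf g(p,V)=\mathbf g(p',V')=0\ \text{ and }\ V-V'\in X_0\quad\Longrightarrow\quad|V-V'|\le C|p-p'|.$$

Let $\mathcal B$ be the projection to $X$ of this local zero set. It is closed, because $p$ ranges over a compact set. Its intersection with any translate of $X_0$ is a Lipschitz image of a subset of $\mathbb R^3$, so it has four-dimensional Lebesgue measure zero. Hence $\mathcal B$ is nowhere dense and shy.

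Since $\mathbb R^3\times X$ is separable and metrisable, countably many such neighbourhoods cover each $\mathcal Z_r$. Countable unions of negligible sets are negligible.

Thus, for $V$ outside one negligible set, the spectrum has no isolated points for any $\lambda\ne0$ and any irrational flux. It contains no interval in the setting of Theorem A, and it has measure zero in the setting of Theorem B. ∎
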